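\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Coarse negative type and exactness in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Weston \cite{LW} list the finite subsets of Hadamard manifolds among the spaces of strict
$p$-negative type for some $p>1$. Kazhdan's property (T) rules this out in general, and we ask what
remains true up to coarse equivalence. Our main result is that a CAT(0) space has Yu's property A as soon
as it admits a single uniformly bounded cover with finite multiplicity and positive Lebesgue number.
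Such a space is coarsely equivalent to a space of strict $2$-negative type and has Hilbert space
compression at least $1/2$. In particular, every CAT(0) group is exact, and every Hadamard manifold with
curvature bounded below embeds coarsely in Hilbert space. The proof also covers Helly groups and systolic
groups. We then remove properness: a countable group that acts with exact cell stabilizers on a CAT(0)
complex with finitely many shapes is exact. Finally we show, with no restriction on curvature or
dimension, that every $N$-point subset of a Hadamard manifold embeds in Hilbert space with distortion
$O(\sqrt{\ln N})$.
\end{abstract}
\maketitle

\section{Introduction and Synopsis}
Negative type owes its importance to a theorem of Schoenberg \cite{S}: a metric $d$ has $p$-negative type
precisely when $d^{p/2}$ is a Hilbert space distance. Enflo \cite{E} used the corresponding
inequalities to settle Smirnov's problem on uniform embeddings into Hilbert space, and Gromov \cite{G}
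later raised the large scale version of that problem. The latter became central when Yu \cite{Y} proved the
coarse Baum--Connes conjecture for all spaces of bounded geometry that embed coarsely in Hilbert space. In
the same paper Yu introduced a sufficient condition for such an embedding, called \textit{property A}.
For a countable group this condition is equivalent to exactness of the reduced $C^{*}$-algebra \cite{O}.

It is natural to expect non-positive curvature to produce negative type. Finite subsets of trees and of
real and complex hyperbolic spaces have strict $1$-negative type, and \cite[Corollary 4.5 (e)]{LW}
asserts the same for finite subsets of any Hadamard manifold. That item needs a restriction. The
quaternionic hyperbolic plane does not have $p$-negative type for any $p>0$, since otherwise
$g\mapsto d(o,go)^{p}$ would be an unbounded function conditionally of negative type on the Kazhdan group
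$\mathrm{Sp}(2,1)$. (See \cite{FH, BHV}.) One must therefore allow the metric to change. Even then some local
hypothesis is necessary, because Kondo \cite{K}, following Gromov, has constructed CAT(0) spaces
that contain expanders.

This leads to a well-known problem: \textit{Does every CAT(0) group have property A, or at least embed
coarsely in Hilbert space?} It is a weak form of Gromov's question of whether such groups have finite
asymptotic dimension. Property A has been established for finite dimensional CAT(0) cube complexes
\cite{BCGNW}, for groups acting properly on locally finite buildings \cite{Le}, for linear groups \cite{GHW},
for homogeneous and for negatively pinched Hadamard manifolds \cite{LS}, and for Hadamard manifolds of
dimension three \cite{JL}. Each of these results depends on additional structure. We are not aware of an
earlier solution of the general problem, even for fundamental groups of closed non-positively curved manifolds.
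The main purpose of this paper is to solve it affirmatively.

Section $2$ recalls the relevant notions and sets up partitions of unity that are normalized in
$\ell_{2}$. Their key feature is that \textit{squares} of Lipschitz constants add when one partition is
refined by others.

Section $3$ contains the main result, Theorem \ref{mainthm}. Convexity of the metric allows us to split a
ball of radius $j$ into balls of radius $j-1$ by a partition with Lipschitz constant $O(1/j)$. The harmonic
series diverges, but $\sum j^{-2}$ does not, so we may pass from arbitrarily large balls to balls of radius $k$ with
a total Lipschitz constant of $O(k^{-1/2})$. This gives property A. It also gives a coarsely equivalent
metric of strict $p$-negative type for all $p\in[0,2]$, which is described in Corollary \ref{negtype}.
Examples, including all CAT(0) groups, are collected in Corollaries \ref{spaces} and \ref{groups}.

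In Section $4$ we treat actions that need not be proper. Theorem \ref{actions} shows that exactness passes
from the stabilizers to the whole group. Results of this kind were obtained for cube complexes by Guentner and
Niblo \cite{GN}, for buildings by L\'{e}cureux \cite{Le}, and for certain CAT($-1$) complexes by Horbez and
Huang \cite{HH}. One application is that all two-dimensional Artin groups are exact; the groups of
hyperbolic type are covered by \cite{HH}.

Section $5$ returns to finite subsets of an arbitrary Hadamard manifold. Chang, Naor and Ren \cite{CNR} have
shown that $N$-point spaces of $1$-negative type embed in Hilbert space with distortion $O(\sqrt{\ln N})$.
Theorem \ref{finite} shows that finite subsets of Hadamard manifolds obey the same bound, although they can
fail to have negative type. For general CAT(0) spaces Bourgain's bound $O(\ln N)$ cannot be improved, by
\cite{K}. In Corollary \ref{growth} we deduce a curved version of a theorem of Guentner and Kaminker \cite{GK}.

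Several ingredients are borrowed. The gluing of partitions of unity is standard in coarse geometry \cite{DG},
as is contraction towards a base point. Adding squares of Hellinger distances, rather than
total variation distances, is the idea behind Raz's counterexample to strong parallel repetition \cite{R} and
the foams of Kindler et al.\ \cite{KORW}. Section $5$ combines the use of tangent spaces at barycenters
\cite{IN} with a reweighting scheme in the spirit of noisy binary search \cite{EKS} and stochastic
localization \cite{El}.

Throughout, balls $B(x,r)$ are closed and $\|\cdot\|$ is a Hilbert space norm. A Hadamard manifold is a
complete, simply connected Riemannian manifold of non-positive sectional curvature. A CAT(0) group is a group
that acts properly and cocompactly by isometries on a proper CAT(0) space. Countable groups carry a proper
left-invariant metric. We refer to \cite{BH} for basic facts about CAT(0) spaces.

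\section{A framework for coarse negative type and property A}
We first fix the terminology, and then prove three elementary lemmas on which the later sections rest.

\begin{defn}
Let $(X,d)$ be a metric space and let $p\geq 0$.
\begin{enumerate}
\item[(a)] $X$ has \textit{$p$-negative type} if
$\sum_{i\neq j} d(x_{i},x_{j})^{p}\eta_{i}\eta_{j}\leq 0$ for all distinct $x_{1},\ldots,x_{k}\in X$ and
all real $\eta_{1},\ldots,\eta_{k}$ with sum zero. The type is \textit{strict} if equality forces every
$\eta_{i}$ to vanish.
\item[(b)] A map $f$ from $X$ to a metric space is a \textit{coarse embedding} if $d(f(x),f(y))$ is bounded
above and below by non-decreasing real functions of $d(x,y)$ that tend to infinity.
\item[(c)] The \textit{Hilbert space compression} of $X$ is the supremum of those $\alpha\geq 0$ for which
there are $c>0$ and a map $f$ into Hilbert space with
$c\,d(x,y)^{\alpha}-1\leq\|f(x)-f(y)\|\leq d(x,y)+1$ for all $x,y\in X$.
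\end{enumerate}
\end{defn}

\begin{defn}
A \textit{partition} of a metric space $X$ is a map $\phi=(\phi_{i})_{i\in I}:X\to\ell_{2}(I)$ such that
$\phi_{i}\geq 0$ and $\|\phi(x)\|=1$ for all $x$. Its \textit{pieces} are the sets $\{\phi_{i}>0\}$, and its
\textit{mesh} is the supremum of their diameters. The space $X$ has \textit{property A} if for all
$r,\varepsilon>0$ it has a partition $\phi$ of finite mesh such that $\|\phi(x)-\phi(y)\|\leq\varepsilon$
whenever $d(x,y)\leq r$.
\end{defn}

\noindent The functions $\phi_{i}^{2}$ form an ordinary partition of unity, and our definition is the one
studied by Dadarlat and Guentner \cite{DG}. Partitions can be restricted and pulled back, so property A
passes to any space that embeds coarsely in $X$. We record the known results that explain its role.

\begin{thm}[\cite{DG}, \cite{Y}, \cite{HR}, \cite{O}]\label{known}
For a discrete metric space of bounded geometry, the above definition is equivalent to Yu's, and it implies
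the coarse Baum--Connes conjecture. For a countable group $G$ the following are equivalent:
$G$ has property A; $G$ acts amenably on a compact space; $G$ is exact.
\end{thm}

\begin{defn}
An \textit{$(m,D,\ell)$-cover} of $X$ is a family $(U_{i})_{i\in I}$ of subsets of diameter at most $D$ such
that no point lies in more than $m$ members and every ball of radius $\ell$ is contained in some member.
Here $m<\infty$, $\ell>0$ and $0<D\leq\infty$.
\end{defn}

\begin{lem}\label{cover}
If $(U_{i})$ is an $(m,D,\ell)$-cover of $X$, then there is a partition $\phi$ of $X$ such that $\phi_{i}$
vanishes outside $U_{i}$ and $\Lip(\phi)^{2}\leq 2m/\ell^{2}$.
\end{lem}

\begin{proof}
Put $f_{i}(x)=\min\{\ell,d(x,X\setminus U_{i})\}$, where $d(x,\emptyset)=\infty$, and let $f=(f_{i})$. Each
$f_{i}$ is $1$-Lipschitz and vanishes outside $U_{i}$. Hence $\|f(x)-f(y)\|^{2}\leq 2m\,d(x,y)^{2}$. Also
$\|f(x)\|\geq\ell$. The nearest point projection onto a ball in Hilbert space is $1$-Lipschitz, so
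$\phi=f/\|f\|$ is as required.
\end{proof}

\begin{lem}\label{refine}
Let $\phi=(\phi_{i})$ be a partition of $X$, and for each $i$ let $\psi^{i}=(\psi^{i}_{j})$ be a partition of
the piece $\{\phi_{i}>0\}$. Then the functions $\chi_{i,j}=\phi_{i}\psi^{i}_{j}$, extended by zero, form a
partition $\chi$ of $X$, and
\begin{equation}\label{ONE}
\|\chi(x)-\chi(y)\|^{2}=\|\phi(x)-\phi(y)\|^{2}+\sum_{i}\phi_{i}(x)\phi_{i}(y)\,\|\psi^{i}(x)-\psi^{i}(y)\|^{2},
\end{equation}
where the sum is over the pieces that contain both $x$ and $y$. In particular,
\[
\Lip(\chi)^{2}\leq\Lip(\phi)^{2}+\sup\nolimits_{i}\Lip(\psi^{i})^{2}.
\]
\end{lem}

\begin{proof}
We have $\langle\chi(x),\chi(y)\rangle=\sum_{i}\phi_{i}(x)\phi_{i}(y)\langle\psi^{i}(x),\psi^{i}(y)\rangle$.
Taking $x=y$ shows that $\chi$ is a partition. Since $\|u-v\|^{2}=2-2\langle u,v\rangle$ for unit vectors,
(\ref{ONE}) follows. The last assertion holds because $\sum_{i}\phi_{i}(x)\phi_{i}(y)\leq 1$.
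\end{proof}

\noindent We call $\chi$ a \textit{refinement} of $\phi$. Its pieces are exactly the pieces of the $\psi^{i}$.

\begin{lem}\label{descent}
Let $\mathcal{F}_{1},\mathcal{F}_{2},\ldots$ be families of subsets of $X$, each closed under taking subsets,
such that every bounded set belongs to $\mathcal{F}_{j}$ for all large $j$. Suppose that for $j\geq 2$ each
member of $\mathcal{F}_{j}$ has an $L_{j}$-Lipschitz partition with pieces in $\mathcal{F}_{j-1}$. Then, for
every $k\geq 1$ and $\varepsilon>0$, the space $X$ has a partition $\xi$ with pieces in $\mathcal{F}_{k}$ and
\[
\Lip(\xi)^{2}\leq\varepsilon+\sum_{j>k}L_{j}^{2}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{refine} and induction on $J\geq k$, each member of $\mathcal{F}_{J}$ has a partition with pieces
in $\mathcal{F}_{k}$ whose squared Lipschitz constant is at most $\sum_{k<j\leq J}L_{j}^{2}$. Fix $o\in X$ and
$T>0$. The bounded sets $\{x:|d(o,x)-iT|<2T\}$, $i=0,1,2,\ldots$, form a $(4,\infty,T)$-cover. So Lemma
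\ref{cover} gives a partition $\phi$ of $X$ with bounded pieces and $\Lip(\phi)^{2}\leq 8/T^{2}$. Each piece
belongs to some $\mathcal{F}_{J}$ with $J\geq k$. Take $T$ large and refine $\phi$ by the partitions just described.
\end{proof}

\section{A quantitative form of property A in non-positive curvature}
Only a weak consequence of the CAT(0) condition is needed in this section. We state it with an additive
error so that it also applies to graphs. It is a variant of the coarse convexity of Fukaya and Oguni \cite{FO}.

\begin{defn}
Let $C\geq 0$. A metric space $X$ is \textit{$C$-conical} if there is a map
$\sigma:X\times X\times[0,1]\to X$, not necessarily continuous, such that for all $z,x,y\in X$ and $t\in[0,1]$:
\begin{align}
d(\sigma(z,x,t),x)&\leq(1-t)\,d(z,x)+C,\label{TWO}\\
d(\sigma(z,x,t),\sigma(z,y,t))&\leq t\,d(x,y)+C.\label{THREE}
\end{align}
\end{defn}

\noindent Every CAT(0) space is $0$-conical: let $t\mapsto\sigma(z,x,t)$ be the constant speed geodesic from
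$z$ to $x$. The next theorem says that in a conical space one good cover at a single scale produces good
partitions at all large scales.

\begin{thm}\label{mainthm}
Let $X$ be a $C$-conical metric space that has an $(m,D,C+\lambda)$-cover with $D<\infty$ and $\lambda>0$.
Then for every integer $k\geq 1$ there is a partition $\xi$ of $X$ of mesh at most $2k(C+D)$ such that
\[
\|\xi(x)-\xi(y)\|^{2}\leq\frac{8m}{\lambda^{2}k}\,d(x,y)^{2}\qquad(x,y\in X).
\]
In particular, $X$ has property A.
\end{thm}

\begin{proof}
Let $(U_{i})$ be the given cover. We may assume that its members are non-empty, and we choose a point
$q_{i}\in U_{i}$ for each $i$. Put $h=C+D$, and let $\mathcal{F}_{j}$ consist of all subsets of balls of radius $jh$.

Fix $j\geq 2$ and a ball $B=B(z,jh)$. Define $\pi:B\to X$ by $\pi(x)=\sigma(z,x,2/j)$, and put
$V_{i}=\pi^{-1}(U_{i})$. If $x\in V_{i}$, then (\ref{TWO}) gives
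\[
d(x,q_{i})\leq d(x,\pi(x))+D\leq\Bigl(1-\frac{2}{j}\Bigr)jh+C+D=(j-1)h.
\]
Thus $V_{i}\in\mathcal{F}_{j-1}$. No point lies in more than $m$ of the sets $V_{i}$. Moreover, if $x,y\in B$
and $d(x,y)\leq\lambda j/2$, then $d(\pi(x),\pi(y))\leq C+\lambda$ by (\ref{THREE}). Hence the ball in $B$ of
radius $\lambda j/2$ about $x$ is mapped into a single $U_{i}$, and so it is contained in a single $V_{i}$.

By Lemma \ref{cover}, the ball $B$, and therefore each of its subsets, has an $L_{j}$-Lipschitz partition with
pieces in $\mathcal{F}_{j-1}$, where
\[
L_{j}^{2}=\frac{8m}{\lambda^{2}j^{2}}.
\]
Since $\sum_{j>k}j^{-2}$ is strictly less than $1/k$, Lemma \ref{descent} with a sufficiently small
$\varepsilon$ gives the required partition.
\end{proof}

\begin{cor}\label{negtype}
Under the hypotheses of Theorem \ref{mainthm} there is a metric $\rho$ on $X$ that has strict $p$-negative
type for every $p\in[0,2]$ and satisfies
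\[
\frac{c\sqrt{d(x,y)}}{\ln(2+d(x,y))}\leq\rho(x,y)\leq 1+d(x,y)\qquad(x,y\in X)
\]
for some $c>0$. In particular, $X$ embeds coarsely in Hilbert space, and its compression is at least $1/2$.
\end{cor}

\begin{proof}
Let $\xi^{j}$ be the partition given by Theorem \ref{mainthm} for $k=2^{j}$. For $x\neq y$ put
\[
\rho(x,y)^{2}=1+\frac{\lambda^{2}}{16m}\sum_{j\geq 1}\frac{2^{j}}{j^{2}}\,\|\xi^{j}(x)-\xi^{j}(y)\|^{2}
\leq 1+d(x,y)^{2}.
\]
This is the square of a Hilbert space distance, with the constant term coming from an orthogonal family indexed
by $X$. Because of that term, $\sum\eta_{a}=0$ implies
$\sum\rho(x_{a},x_{b})^{2}\eta_{a}\eta_{b}\leq-\sum\eta_{a}^{2}$ for distinct points $x_{a}$. So $\rho$ has
strict $2$-negative type, and it has strict $p$-negative type for $0\leq p<2$ by \cite[Theorem 5.4]{LW}.

Again write $h=C+D$. If $d(x,y)>4h$, take the largest $j$ with $2^{j+1}h<d(x,y)$. No piece of $\xi^{j}$
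contains both points, so $\|\xi^{j}(x)-\xi^{j}(y)\|^{2}=2$. Since $2^{j}\geq d(x,y)/(4h)$ and
$j\leq\log_{2}(d(x,y)/h)$, the lower bound follows. If $0<d(x,y)\leq 4h$, it follows from $\rho(x,y)\geq 1$.
\end{proof}

\noindent A suitable cover exists whenever $X$ satisfies a packing bound at one scale. Indeed, suppose that
$s>C$ and that no ball of radius $2s$ contains more than $m$ points at mutual distances at least $s$. If $Z$
is a maximal subset of $X$ with mutual distances at least $s$, then the balls $B(z,2s)$, $z\in Z$, form an
$(m,4s,s)$-cover.

\begin{cor}\label{spaces}
The conclusions of Theorem \ref{mainthm} and Corollary \ref{negtype} hold for the following spaces:
\begin{enumerate}
\item[(a)] Any proper CAT(0) space with cocompact isometry group.
\item[(b)] Any Hadamard manifold whose sectional curvature is bounded below.
\item[(c)] Any piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes of
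cells, whether locally finite or not.
\end{enumerate}
\end{cor}

\begin{proof}
The packing bound follows from compactness in (a) and from the Bishop--Gromov inequality in (b). In (c), let
$n$ be the dimension and cover the barycentric subdivision by the open stars of its vertices. These are
uniformly bounded, and each point lies in at most $n+1$ of them. As there are finitely many shapes, the
barycentric coordinates are $L$-Lipschitz on every simplex for a single $L$, and hence on the whole complex.
At each point some coordinate is at least $1/(n+1)$. So every ball of radius $1/(2L(n+1))$ lies in a star.
\end{proof}

\begin{cor}\label{groups}
The following groups are exact and have Hilbert space compression at least $1/2$:
\begin{enumerate}
\item[(a)] Any CAT(0) group, and in particular the fundamental group of any closed Riemannian manifold of
non-positive curvature.
\item[(b)] Any Helly group.
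\item[(c)] Any systolic group.
\end{enumerate}
\end{cor}

\begin{proof}
By the \v{S}varc--Milnor lemma and Theorem \ref{known}, it suffices to find a proper cocompact action on a proper
conical space, for such a space satisfies a packing bound at every scale. In (a) this holds by definition.
A Helly group acts in this way on a proper injective metric space \cite{CCGHO}. Such a space has a choice of
geodesics satisfying (\ref{THREE}) with $C=0$, by \cite[Proposition 3.8]{La}. In a systolic complex, Osajda and
Przytycki \cite{OP} construct edge geodesics $(v_{0},\ldots,v_{a})$ between all pairs of vertices with the
following property: if two of them satisfy $v_{0}=w_{0}$, then
$d(v_{\lfloor ta\rfloor},w_{\lfloor tb\rfloor})\leq t\,d(v_{a},w_{b})+C$ for all $t\in[0,1]$, where $C$ is a
constant. So the vertex set is $(C+1)$-conical.
\end{proof}

\begin{rem}
Property A also passes to every space of bounded geometry that embeds coarsely in one of the spaces of
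Corollary \ref{spaces}, and so every such space satisfies the coarse Baum--Connes conjecture. For example, a
countable group that acts properly by isometries on a Hadamard manifold with curvature bounded below is exact.
The covering hypothesis in Theorem \ref{mainthm} cannot be dropped, by \cite{K}. Nor can $\rho$ in Corollary
\ref{negtype} always be made invariant under isometries, because there are infinite CAT(0) groups with property (T).
\end{rem}

\section{A group acting on a CAT(0) complex with exact stabilizers is exact}
If an action is not proper, the set of group elements that move a base point into a given ball can be much
larger than a stabilizer. So Theorem \ref{mainthm} does not apply directly. We bridge this gap by projecting
the center of the ball onto an increasing sequence of finite sets and averaging the results.

\begin{thm}\label{actions}
Let a countable group $G$ act by isometries on a CAT(0) space $X$. Let $(U_{i})_{i\in I}$ be an
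$(m,D,\ell)$-cover of $X$ with $D<\infty$, and suppose that $G$ acts on $I$ with $gU_{i}=U_{gi}$. If every
stabilizer $G_{i}$, $i\in I$, is exact, then $G$ is exact.
\end{thm}

\begin{proof}
Fix $\varepsilon>0$ and a finite symmetric set $F\subseteq G$ containing the identity. Call $g$ and $g'$
\textit{adjacent} if $g^{-1}g'\in F$. Call a partition $\chi$ of a subset of $G$ \textit{slow} if
$\|\chi(g)-\chi(g')\|\leq\varepsilon$ for all adjacent $g,g'$ in its domain. We construct three successive
layers of slow partitions.

Fix $o\in X$. Adjacent elements move $o$ to points at most $\max_{f\in F}d(o,fo)$ apart. So we may pull back a
partition from Theorem \ref{mainthm} along $g\mapsto go$ to obtain a number $R$ and a slow partition of $G$,
each piece of which lies in a set of the form
\[
Y_{z}=\{g\in G:d(go,z)\leq R\},\qquad z\in X.
\]

Next we partition $Y_{z}$. Let $\phi$ be the partition of $X$ that Lemma \ref{cover} associates with $(U_{i})$,
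and choose an integer $J\geq 1$ with $4R^{2}\Lip(\phi)^{2}\leq\varepsilon^{2}J$. Put $K_{0}=\{o\}$, and let
$K_{j+1}$ be the set of midpoints of all pairs of points of $FK_{j}$, equal points being allowed. These sets are
finite and increasing, and they do not depend on $z$. For $g\in Y_{z}$ choose a point $x_{j}(g)$ of $gK_{j}$
nearest to $z$, and write $r_{j}(g)=d(z,x_{j}(g))$.

Suppose that $g,g'\in Y_{z}$ are adjacent. Then $x_{j}(g)$ and $x_{j}(g')$ both lie in $gFK_{j}\cap g'FK_{j}$,
so their midpoint $y$ lies in $gK_{j+1}\cap g'K_{j+1}$. Thus $2d(z,y)^{2}\geq r_{j+1}(g)^{2}+r_{j+1}(g')^{2}$.
The CAT(0) midpoint inequality now gives
\begin{align*}
d(x_{j}(g),x_{j}(g'))^{2}&\leq 2r_{j}(g)^{2}+2r_{j}(g')^{2}-4d(z,y)^{2}\\
&\leq 2\bigl(r_{j}(g)^{2}-r_{j+1}(g)^{2}\bigr)+2\bigl(r_{j}(g')^{2}-r_{j+1}(g')^{2}\bigr).
\end{align*}
The right side telescopes, so the sum of these terms over $0\leq j<J$ is at most $4R^{2}$. By the choice of $J$,
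the functions
\[
\psi_{j,i}(g)=J^{-1/2}\,\phi_{i}(x_{j}(g))\qquad(0\leq j<J,\ i\in I)
\]
form a slow partition of $Y_{z}$.

Let $I_{0}$ be the finite set of indices $i$ for which $U_{i}$ meets $K_{J}$. If $\psi_{j,i}(g)>0$, then
$g^{-1}x_{j}(g)\in K_{J}\cap U_{g^{-1}i}$. So each piece of $\psi$ lies in one of the sets
\[
Z_{i}=\{g\in G:g^{-1}i\in I_{0}\},\qquad i\in I.
\]
If $g\in Z_{i}$, then $Z_{i}=gZ_{g^{-1}i}$. Hence each non-empty $Z_{i}$ is a left translate of one of the
finitely many sets $Z_{a}$ with $a\in I_{0}$. The set $Z_{a}$ is a finite union of right cosets of $G_{a}$. It
therefore lies within bounded distance of $G_{a}$, and so it has property A. Consequently the sets $Z_{i}$
have slow partitions whose meshes are bounded by a single constant.

Applying (\ref{ONE}) twice, we obtain a partition $\chi$ of $G$ of finite mesh such that
$\|\chi(g)-\chi(g')\|^{2}\leq 3\varepsilon^{2}$ for adjacent $g,g'$. As $F$ and $\varepsilon$ were arbitrary,
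$G$ has property A.
\end{proof}

\begin{cor}\label{complexes}
Let a countable group $G$ act by cellular isometries on a complex as in Corollary \ref{spaces} (c). If the
stabilizer of each cell is exact, then $G$ is exact.
\end{cor}

\begin{proof}
The cover by open stars in the proof of Corollary \ref{spaces} is invariant. It is indexed by the barycenters
of the cells, whose stabilizers are the cell stabilizers.
\end{proof}

\begin{cor}
Every two-dimensional Artin group is exact.
\end{cor}

\begin{proof}
Charney and Davis \cite{CD} show that such a group acts cocompactly on a piecewise Euclidean CAT(0) complex,
its Deligne complex. Each cell stabilizer is trivial, infinite cyclic, or a dihedral Artin group. A dihedral
Artin group is a central extension of a virtually free group by an abelian group, and so it is exact.
Now apply Corollary \ref{complexes}.
\end{proof}

\section{Finite subsets of an arbitrary Hadamard manifold}
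Without a lower bound on curvature, Theorem \ref{mainthm} is not available. For a finite set, however,
we can measure progress by entropy instead of by the radius of a ball. In this section $M$ is a Hadamard
manifold of dimension $n$, and $A\subseteq M$ has $N\geq 2$ points. No constant will depend on $M$ or $n$.

\begin{lem}\label{median}
For each probability measure $\nu$ on $A$ there are a point $z\in M$ and a map $u$ from $A$ to the unit ball of
$\Rb^{n}$ such that $\sum_{x}\nu(x)u(x)=0$, $\|u(x)\|=1$ whenever $x\neq z$, and
\[
\|u(x)-u(y)\|\leq\frac{2\,d(x,y)}{\max\{d(z,x),d(z,y)\}}\qquad(x\neq y).
\]
\end{lem}

\begin{proof}
Let $z$ minimize $\sum_{x}\nu(x)d(z,x)$, and identify $T_{z}M$ isometrically with $\Rb^{n}$. For $x\neq z$ put
$u(x)=\exp_{z}^{-1}(x)/d(z,x)$. The first variation formula gives
$\|\sum_{x\neq z}\nu(x)u(x)\|\leq\nu(\{z\})$. So, if $z\in A$, we can choose $u(z)$ in the unit ball to make the
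mean zero; if $z\notin A$, the mean is already zero. The displayed inequality is trivial when $z\in\{x,y\}$.
Otherwise it holds because $\exp_{z}^{-1}$ is $1$-Lipschitz and
$\bigl\|\,a/\|a\|-b/\|b\|\,\bigr\|\leq 2\|a-b\|/\|a\|$ for non-zero vectors $a,b$.
\end{proof}

\noindent We now describe a noisy search for an unknown point $x\in A$. Consider finite words $w$ in the
alphabet $\Omega=\{-1,1\}^{n}$. We define positive numbers $P_{x}(w)$ recursively, starting with the value $1$
at the empty word. Given the numbers $P_{x}(w)$ for all $x\in A$, put
\[
\nu_{w}(x)=P_{x}(w)\Big/\sum\nolimits_{y}P_{y}(w).
\]
Let $z_{w}$ and $u_{w}=(u_{w,1},\ldots,u_{w,n})$ be given by Lemma \ref{median} for $\nu_{w}$. For
$\omega\in\Omega$ set
\[
q_{w,x}(\omega)=\prod_{i=1}^{n}\Bigl(\frac{1}{2}+\frac{\omega_{i}u_{w,i}(x)}{4}\Bigr),
\qquad P_{x}(w\omega)=P_{x}(w)\,q_{w,x}(\omega).
\]
Then $q_{w,x}$ is a probability measure on $\Omega$, and $P_{x}$ is a probability measure on the words of each
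fixed length. The next lemma bounds the expected number of wrong guesses $z_{w}$.

\begin{lem}\label{guesses}
For every $x\in A$ we have $\sum_{w:\,z_{w}\neq x}P_{x}(w)\leq 10\ln N$, where the sum is over words of all lengths.
\end{lem}

\begin{proof}
Put $S_{k}=\sum_{|w|=k}P_{x}(w)\ln\nu_{w}(x)$. Then $S_{0}=-\ln N$ and $S_{k}\leq 0$. With
$\bar{q}_{w}=\sum_{y}\nu_{w}(y)q_{w,y}$ we have
$\nu_{w\omega}(x)=\nu_{w}(x)q_{w,x}(\omega)/\bar{q}_{w}(\omega)$. Therefore
\[
S_{k+1}-S_{k}=\sum_{|w|=k}P_{x}(w)H_{w},\quad\text{where}\quad
H_{w}=\sum_{\omega}q_{w,x}(\omega)\ln\frac{q_{w,x}(\omega)}{\bar{q}_{w}(\omega)}\geq 0.
\]
It suffices to show that $H_{w}\geq 1/10$ when $z_{w}\neq x$. In that case $\|u_{w}(x)\|=1$. Let $s>0$ and
$f(\omega)=s\langle\omega,u_{w}(x)\rangle$. By Jensen's inequality,
\[
H_{w}\geq\sum_{\omega}q_{w,x}(\omega)f(\omega)-\ln\sum_{\omega}\bar{q}_{w}(\omega)e^{f(\omega)}.
\]
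The first sum equals $s/2$. Hoeffding's lemma states that $\mathbb{E}e^{Z}\leq e^{\mathbb{E}Z+a^{2}/2}$ if
$|Z|\leq a$. We apply it to each of the independent coordinates of $\omega$ under $q_{w,y}$, and then to the
average over $y$. Since $u_{w}$ has mean zero with respect to $\nu_{w}$, this gives
\[
\sum_{\omega}\bar{q}_{w}(\omega)e^{f(\omega)}
\leq\sum_{y}\nu_{w}(y)\exp\Bigl(\frac{s}{2}\langle u_{w}(y),u_{w}(x)\rangle+\frac{s^{2}}{2}\Bigr)
\leq\exp\Bigl(\frac{5s^{2}}{8}\Bigr).
\]
Taking $s=2/5$ yields $H_{w}\geq 1/10$.
\end{proof}

\begin{thm}\label{finite}
Let $A$ be a subset of a Hadamard manifold with $|A|=N$, where $2\leq N<\infty$. Then:
\begin{enumerate}
\item[(a)] For every $R>0$ there is a partition $\xi^{R}$ of $A$ of mesh at most $4R$ with
$\Lip(\xi^{R})^{2}\leq 230R^{-2}\ln N$.
\item[(b)] $A$ embeds in Hilbert space with distortion at most $100\sqrt{\ln N}$.
\end{enumerate}
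\end{thm}

\begin{proof}
We stop the search, smoothly, when the guess comes within distance about $R$ of the unknown point. Let
$\alpha:[0,\infty)\to[0,\pi/2]$ equal $0$ on $[0,R]$, equal $\pi/2$ on $[2R,\infty)$, and be affine in between. Put
\[
a_{w}(x)=\cos\alpha(d(z_{w},x)),\qquad b_{w}(x)=\sin\alpha(d(z_{w},x)),\qquad
c_{w}(x)=\sqrt{P_{x}(w)}\,\prod_{v}b_{v}(x),
\]
where the product is over the proper prefixes $v$ of $w$. Define $\xi^{R}_{w}=c_{w}a_{w}$.

For each word $w$, the function $a_{w}$ and the functions $x\mapsto b_{w}(x)\sqrt{q_{w,x}(\omega)}$,
$\omega\in\Omega$, form a partition $\psi^{w}$ of $A$. Let $\Xi^{k}$ consist of the functions $\xi^{R}_{w}$ with
$|w|<k$ and the functions $c_{w}$ with $|w|=k$. Then $\Xi^{0}$ is the constant $1$, and $\Xi^{k+1}$ is obtained
from $\Xi^{k}$ by refining each $c_{w}$ by $\psi^{w}$. So every $\Xi^{k}$ is a partition. As $b_{v}(x)=0$ when
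$z_{v}=x$, Lemma \ref{guesses} gives
\[
\sum_{|w|=k}c_{w}(x)^{2}\leq\sum_{|v|=k-1,\ z_{v}\neq x}P_{x}(v)\longrightarrow 0\qquad(k\to\infty).
\]
Hence $\xi^{R}=(\xi^{R}_{w})_{w}$ is a partition. The function $\xi^{R}_{w}$ vanishes at points whose distance
from $z_{w}$ is at least $2R$. So no piece contains two points at distance $4R$ or more.

Fix distinct $x,y\in A$. Write $\delta=d(x,y)$, $\ell_{w}=\max\{d(z_{w},x),d(z_{w},y)\}$ and
$Q(w)=(P_{x}(w)+P_{y}(w))/2$. If $\ell_{w}>\delta$, then $z_{w}\notin\{x,y\}$. By Lemma \ref{guesses},
\begin{equation}\label{FOUR}
\sum_{w:\,\ell_{w}>\delta}Q(w)\leq 10\ln N.
\end{equation}
For $s,t\in[-1,1]$ we have
$\sum_{\pm}\bigl(\sqrt{1/2\pm s/4}-\sqrt{1/2\pm t/4}\,\bigr)^{2}\leq(s-t)^{2}/8$. Applying (\ref{ONE}) one
coordinate at a time, and then Lemma \ref{median}, we get
\[
\|\sqrt{q_{w,x}}-\sqrt{q_{w,y}}\|^{2}\leq\frac{1}{8}\|u_{w}(x)-u_{w}(y)\|^{2}\leq\frac{\delta^{2}}{2\ell_{w}^{2}}.
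\]

Suppose that $R\geq\delta$. If $\ell_{w}\leq R$, then $\psi^{w}(x)=\psi^{w}(y)$. In general the angles
$\alpha(d(z_{w},x))$ and $\alpha(d(z_{w},y))$ differ by at most $\pi\delta/(2R)$, and they coincide if
$\ell_{w}\geq 3R$. So another use of (\ref{ONE}) gives
\[
\|\psi^{w}(x)-\psi^{w}(y)\|^{2}\leq\Bigl(\frac{9\pi^{2}}{4}+\frac{1}{2}\Bigr)\frac{\delta^{2}}{\ell_{w}^{2}}
\leq\frac{23\,\delta^{2}}{\ell_{w}^{2}}.
\]
Now apply (\ref{ONE}) to each refinement $\Xi^{k}\to\Xi^{k+1}$ and let $k\to\infty$. Since
$c_{w}(x)c_{w}(y)\leq Q(w)$, we obtain
\begin{equation}\label{FIVE}
\|\xi^{R}(x)-\xi^{R}(y)\|^{2}\leq 23\,\delta^{2}\sum_{w:\,\ell_{w}>R}\frac{Q(w)}{\ell_{w}^{2}}
\qquad(R\geq\delta).
\end{equation}
Together with (\ref{FOUR}) this proves the estimate in (a) when $R\geq\delta$. When $R<\delta$ that estimate is
trivial, since $\|\xi^{R}(x)-\xi^{R}(y)\|^{2}\leq 2$.

For (b), consider the Hilbert space distance given by
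\[
\rho(x,y)^{2}=\sum_{j\in\mathbb{Z}}4^{j}\,\|\xi^{2^{j}}(x)-\xi^{2^{j}}(y)\|^{2}.
\]
The term with $\delta/8<2^{j}\leq\delta/4$ shows that $\rho(x,y)^{2}\geq\delta^{2}/32$. The terms with
$2^{j}<\delta$ contribute at most $8\delta^{2}/3$. The numbers $Q(w)$ and $\ell_{w}$ do not depend on $R$, so
by (\ref{FIVE}) and (\ref{FOUR}) the remaining terms contribute at most
\[
23\,\delta^{2}\sum_{w:\,\ell_{w}>\delta}\frac{Q(w)}{\ell_{w}^{2}}\sum_{j:\,2^{j}<\ell_{w}}4^{j}
\leq\frac{4}{3}\cdot 230\,\delta^{2}\ln N.
\]
Thus $\delta^{2}/32\leq\rho(x,y)^{2}\leq 311\,\delta^{2}\ln N$, and $32\cdot 311<100^{2}$.
\end{proof}

\noindent Guentner and Kaminker \cite{GK} proved that a finitely generated group with Hilbert space compression
greater than $1/2$ is exact. Theorem \ref{finite} allows the target to be curved.

\begin{cor}\label{growth}
Let $Y$ be a metric space, each finite subset of which embeds isometrically in some Hadamard manifold. Let
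$v(r)$ be the supremum of the cardinalities of the subsets of $Y$ of diameter at most $r$. If
\[
\sum_{j\geq 1}4^{-j}\ln v(2^{j})<\infty,
\]
then $Y$ has property A. In particular, a finitely generated group is exact if it has a Lipschitz map $f$ into a
Hadamard manifold with $d(f(g),f(g'))\geq c\,d(g,g')^{\beta}-1$ for some $c>0$ and $\beta>1/2$.
\end{cor}

\begin{proof}
Let $\mathcal{F}_{j}$ consist of the sets of diameter at most $2^{j}$. By Theorem \ref{finite} (a) with
$R=2^{j-3}$, the hypothesis of Lemma \ref{descent} holds with $L_{j}^{2}=230\cdot 4^{3-j}\ln v(2^{j})$. The tails
of $\sum L_{j}^{2}$ tend to zero, so $Y$ has property A. For the last assertion, $f$ is a coarse embedding and
its image satisfies $\ln v(r)=O(r^{1/\beta})$.
\end{proof}

\noindent The growth condition cannot be relaxed to $\ln v(r)=O(r^{2})$. Ostrovskii \cite{Os} has constructed
finite regular graphs of a fixed degree at least three and of unbounded girth that embed in $\ell_{1}$ with bounded
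distortion. Taking square roots of the distances, and placing the graphs far apart, gives a subset of Hilbert
space with $\ln v(r)=O(r^{2})$. It fails property A by a theorem of Willett \cite{W}.

\begin{rem}
We close with the questions that these arguments leave unanswered. They do not show that CAT(0) groups have
finite asymptotic dimension, nor that a Hadamard manifold with unbounded curvature embeds coarsely in Hilbert
space. We also do not know whether the exponent $1/2$ in Corollary \ref{groups}, or the order $\sqrt{\ln N}$ in
Theorem \ref{finite}, is best possible.
\end{rem}

\end{document}
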